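\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\Bb}{\overline{\mathbb B}}
\newcommand{\HH}{\mathbb H}
\newcommand{\N}{\mathcal N}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Ar}{Area}
\DeclareMathOperator{\length}{length}

\begin{document}

\title[Flat $\PU(n,1)$-Structures with Large Toledo Invariants]
{The Mapping Class Group Action on Flat $\PU(n,1)$-Structures with Large Toledo Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

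\begin{abstract}
For a closed surface of genus $g>1$, the components of the moduli space of flat $\PU(n,1)$-connections are indexed by the Toledo invariant $\tau$, a multiple of $2/(n+1)$ with $|\tau|\le 2g-2$. This paper determines all orbit closures and all ergodic invariant Radon measures of the mapping class group on the components with $|\tau|>2g-2-\varepsilon$, where $\varepsilon>0$ is independent of $g$ and $n$. Every orbit closure is a locally finite union of compact tori, swept out by Dehn twists along disjoint curves. On the non-maximal components in this range the action is not proper, and it is not ergodic on any set of positive symplectic measure. (Such components exist once $n$ is large, and their number grows linearly with $n$.)
\end{abstract}
\maketitle

\section{Introduction and Results}

Let $X$ be a closed oriented surface of genus $g>1$, and let
$$
\N_B(p,q)=\Hom^+(\pi_1(X),\PU(p,q))/\PU(p,q),\qquad p\ge q>0,
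$$
be the Betti moduli space of semi-simple representations. Its points have a Chern class and a Toledo invariant $\tau$, with $|\tau|\le 2q(g-1)$. The locus on which both invariants are fixed is connected. This was proved by Goldman for $\PU(1,1)$ \cite{Go1}, by Xia for $\PU(2,1)$ \cite{Xi}, by Markman and Xia for $\PU(p,p)$ and large $\tau$ \cite{MX}, and in general by Bradlow, Garc\'{\i}a-Prada, Gothen and Heinloth \cite{BGG,BGGH}. For $(p,q)=(n,1)$ the components are the level sets
$$
\N_\tau\subset\N_B(n,1),\qquad \tau\in\tfrac{2}{n+1}\Z,\quad |\tau|\le 2g-2 .
$$

The mapping class group $\Mod(X)$ acts on each component and preserves its symplectic measure. The next problem in Goldman's program is to describe this action \cite{Go4}; see \cite{CMS} for a recent survey. On maximal components the action is properly discontinuous \cite{Wie,La}. For compact groups it is ergodic \cite{Go2,PX}. Goldman conjectured ergodicity on the non-maximal components for $\PU(1,1)$. March\'e and Wolff settled the question in genus two \cite{MW}, and Lin and Wan have treated Euler number zero and small non-zero Euler numbers in higher genus \cite{Li,Wa}. For $n>1$, some non-maximal components are known to contain domains of discontinuity, formed by convex cocompact or simple-stable representations \cite{GKL,Br,RA}. Li and Zhang ask which features of maximal representations persist at non-maximal Toledo invariants, and construct families in which some do \cite{LZ}. As far as we know, the action has not been described on the whole of any non-maximal component with $n>1$.

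A {\em curve} will mean an isotopy class of essential simple closed curves on $X$, and a {\em multicurve} is a set of pairwise disjoint curves. The Dehn twists along a multicurve $\Gamma$ generate a free abelian group $\Tw(\Gamma)$, whose elements are called {\em multitwists}. For a representation $\rho$ into $\PU(n,1)$, let $C(\rho)$ be the set of curves whose holonomy is not loxodromic. Let $E(\rho)\subset C(\rho)$ consist of those whose holonomy is elliptic, that is, fixes a point of complex hyperbolic space. Our main result is the following.

\begin{thm}\label{thm:main}
There is a constant $\varepsilon>0$, independent of $g$ and $n$, such that the following hold whenever $|\tau|>2g-2-\varepsilon$ and $[\rho]\in\N_\tau$.
\begin{enumerate}
\item The set $C(\rho)$ is a multicurve.
\item The closure $O(\rho)$ of $\Tw(E(\rho))\cdot[\rho]$ is homeomorphic to a compact abelian Lie group, on which $\Tw(E(\rho))$ acts by translations. The distinct translates of $O(\rho)$ under $\Mod(X)$ are disjoint and form a locally finite family. Their union is the closure of $\Mod(X)\cdot[\rho]$.
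\item Each orbit closure carries a non-zero invariant Radon measure, unique up to scale. These are all the ergodic invariant Radon measures on $\N_\tau$.
\item A subgroup of finite index in the stabilizer of $[\rho]$ lies in $\Tw(E(\rho))$.
\item The set $\Omega_\tau=\{[\rho']\in\N_\tau: C(\rho')=\emptyset\}$ is open, and $\Mod(X)$ acts on it properly discontinuously.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:both}
Suppose $2g-2-\varepsilon<|\tau|<2g-2$. Then $\Omega_\tau$ is non-empty, and the locus where $E(\rho)\neq\emptyset$ has non-empty interior. The action on $\N_\tau$ is not proper, and it is not ergodic on any invariant set of positive symplectic measure.
\end{thm}

These components are therefore of a third kind: the action has a domain of discontinuity whose complement has interior, yet there is no chaotic part.

\begin{cor}\label{cor:pA}
Suppose $|\tau|>2g-2-\varepsilon$. A subgroup of $\Mod(X)$ containing no non-trivial multitwist acts properly discontinuously on all of $\N_\tau$. Consequently, if $X$ is a fiber of a closed hyperbolic $3$-manifold $M$, then every representation of $\pi_1(M)$ in any $\PU(n,1)$ satisfies $|\tau|\le 2g-2-\varepsilon$ on $X$.
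\end{cor}

Toledo proved that a representation with $|\tau|=2g-2$ acts as a Fuchsian group on a complex geodesic \cite{To}. The estimate behind Theorem \ref{thm:main} also gives a stable form of this result.

\begin{thm}\label{thm:stable}
For each $\mu>0$ there is $\varepsilon(\mu)>0$, independent of $g$ and $n$, with the following property. If $|\tau(\rho)|>2g-2-\varepsilon(\mu)$, then either $\rho$ is discrete, faithful and convex cocompact, or the holonomy of some curve has translation length less than $\mu$.
\end{thm}

\begin{rem}
Non-maximal components satisfy the hypothesis exactly when $n+1>2/\varepsilon$. We have not computed $\varepsilon$, and we obtain nothing new for small $n$. Theorem \ref{thm:main} is optimal up to the value of $\varepsilon$: if $g>2$ and $|\tau|\le 2g-4$, then $\N_\tau$ contains representations that are trivial on a handle, and (1) and (4) fail. For $\PU(p,p)$ the Toledo invariant is an integer, so no non-maximal component is this close to the bound. We do not treat the case $p>q>1$.
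\end{rem}

Section \ref{sec:toledo} expresses $\tau$ as a sum of areas of triangles. Section \ref{sec:pleated} constructs a hyperbolic metric on $X$ and an equivariant map which, on the thick part, is locally close to a complex geodesic (Proposition \ref{prop:straight}). There is no such control inside the thin collars. The main result of Section \ref{sec:length} (Proposition \ref{prop:length}) is a lower bound for the lengths of {\em simple} closed curves that holds nevertheless. The reason is that the two sides of a collar see its core turning in opposite directions, which keeps their images far apart however many times one twists. Both propositions assume that some curve is loxodromic. Section \ref{sec:example} removes this assumption using the connectedness of $\N_\tau$, and proves Theorem \ref{thm:stable}. The remaining statements are proved in Section \ref{sec:dynamics}.

The use of triangle areas goes back to Toledo \cite{To}. Section \ref{sec:pleated} adapts the pleated surfaces of Thurston and Bonahon \cite{Bo}; compare \cite{Sa} for small bending in real hyperbolic space and \cite{Wil} for bending in $\PU(2,1)$. Section \ref{sec:dynamics} combines the classical proof of Fricke's theorem with Goldman's description of Dehn twists as translations \cite{Go2}.

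\section{The Toledo Invariant}\label{sec:toledo}

Let $\B$ be complex hyperbolic $n$-space with holomorphic sectional curvature $-1$, and let $\Bb=\B\cup\partial\B$. In the Siegel model, $\B$ consists of the points $(v,\zeta)\in\C^{n-1}\times\C$ whose {\em height} $y=\operatorname{Im}\zeta-|v|^2$ is positive. The distance between two points is given by
\begin{equation}\label{eq:distance}
\cosh\frac d2=\frac{|\zeta-\bar\zeta'-2i\,v\cdot\bar v'|}{2\sqrt{yy'}} .
\end{equation}
For $n=1$ this is the upper half-plane $\HH$. We refer to \cite{Go3} for the geometry of $\B$. The translation length of $\rho(\gamma)$ is denoted by $\ell_\rho(\gamma)$. It is continuous in $\rho$, and is positive exactly when $\rho(\gamma)$ is loxodromic.

\begin{defin}
A {\em disc} is a holomorphic, totally geodesic, isometric embedding $F:\HH\to\B$. We denote by $\Pi_F:\B\to\HH$ the nearest point projection to $F(\HH)$, followed by $F^{-1}$.
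\end{defin}

An isometry from a geodesic of $\HH$ onto a geodesic of $\B$ extends to a unique disc. The map $\Pi_F$ is $1$-Lipschitz. It is also holomorphic, since $\Pi_F(v,\zeta)=\zeta$ when $F(\zeta)=(0,\zeta)$.

Write $(x|x')_w=\frac12(d(w,x)+d(w,x')-d(x,x'))$. The sectional curvature of $\B$ is at most $-1/4$. Hence there is a constant $h>0$, independent of $n$, with the following properties.
\begin{enumerate}
\item[(H1)] $(x|x'')_w\ge\min\{(x|x')_w,(x'|x'')_w\}-h$.
\item[(H2)] If $(x|x')_w\ge t$, then the points at distance $t$ from $w$ on $[w,x]$ and $[w,x']$ are at most $h$ apart.
\end{enumerate}

For $x_0,x_1,x_2\in\Bb$, let $\Ar(x_0,x_1,x_2)$ be the integral of the K\"ahler form over a triangle with these vertices and geodesic sides. It is zero if two vertices coincide. This function is an invariant alternating cocycle on $\Bb$, bounded by $\pi$, and on $\partial\B$ it is twice Cartan's angular invariant. Any three distinct boundary points can be moved to
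\begin{equation}\label{eq:normal}
(0,0),\quad (v,e^{i\theta}),\quad \infty,\qquad\text{where } |v|^2=\sin\theta,\quad 0\le\theta\le\pi,
\end{equation}
and their area is then $\pi-2\theta$. The number $2\pi\tau(\rho)$ is the integral over $X$ of the pull-back of the K\"ahler form by an equivariant map $\widetilde X\to\B$.

\begin{thm}[\cite{BGGH}, Section 5]\label{thm:connected}
The space $\N_\tau$ is connected.
\end{thm}

The result of \cite{BGGH} is the connectedness of the moduli space of $\UU(p,q)$-Higgs bundles with fixed degrees $(d_P,d_Q)$. This space maps onto the locus of $\N_B(p,q)$ with topological type $(d_P,d_Q)$ modulo $(p,q)$ \cite{BGG}. For $(p,q)=(n,1)$, the type is determined by $\tau=2(d_P-nd_Q)/(n+1)$.

Complex conjugation changes the sign of $\tau$ and commutes with $\Mod(X)$. We therefore assume from now on that
\begin{equation}\label{eq:delta}
0\le\delta:=2g-2-\tau<\tfrac12 .
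\end{equation}

Let $\Gamma$ be a non-empty multicurve and $\Delta$ an ideal triangulation of $X\setminus\Gamma$. It has $4g-4$ triangles, oriented by $X$. The ideal vertices of the lifted triangulation correspond to the sides of the lifts of the curves in $\Gamma$, and have cyclic stabilizers. By Brouwer's theorem, there are $\rho$-equivariant maps $\xi$ from the set of these vertices to $\Bb$. For a triangle $T$ of $\Delta$, write the area of the image of a lift of $T$ as $\pi-2\theta_T$. Then $\theta_T\ge0$.

\begin{lemma}\label{lem:sum}
For every such $\xi$, we have $\sum_T\theta_T=\pi\delta$.
\end{lemma}
\begin{proof}
Consider a finite decomposition of $X$ into polygons, and an equivariant map from the lifted vertices to $\Bb$. Define the area of a polygon by cutting it into triangles. By the cocycle identity, the total area depends neither on the cuts nor on the map. For a map into $\B$ it is $2\pi\tau$.

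Now thicken each curve of $\Gamma$ to an annulus, with one vertex on each boundary circle and one edge joining the two. Draw the edges of $\Delta$ so that they end at these vertices, and map the lifted vertices by $\xi$. The two ends of a lifted boundary edge have the same image. So the annuli contribute nothing, and each remaining polygon contributes the area of the corresponding triangle of $\Delta$. Hence $\sum_T(\pi-2\theta_T)=2\pi\tau$.
\end{proof}

\begin{lemma}\label{lem:nofix}
Let $\Sigma$ be a component of the complement of a multicurve. Then $\rho(\pi_1(\Sigma))$ has no fixed point in $\Bb$.
\end{lemma}
\begin{proof}
We may assume that the multicurve is non-empty. If there were a fixed point, we could choose $\xi$ constant on the vertices of a lift of $\Sigma$. At least two triangles would have $\theta_T=\pi/2$, contradicting Lemma \ref{lem:sum} and (\ref{eq:delta}).
\end{proof}

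\begin{lemma}\label{lem:proper}
Let $\rho_k\to\rho$ be representations of a finitely generated group, and suppose that $\rho$ fixes no point of $\partial\B$. If $g_k\rho_kg_k^{-1}$ converges, then the sequence $g_k\in\PU(n,1)$ is bounded.
\end{lemma}
\begin{proof}
Fix $o\in\B$. For each generator $\gamma$, the isometries $\rho_k(\gamma)$ move $g_k^{-1}o$ a bounded distance. Any accumulation point of $g_k^{-1}o$ in $\partial\B$ would therefore be fixed by $\rho$.
\end{proof}

By Lemma \ref{lem:nofix}, a representation satisfying (\ref{eq:delta}) preserves no isotropic line, so it is semi-simple. By Lemma \ref{lem:proper}, conjugation acts properly on these representations, and the quotient $\N_\tau$ is locally compact and Hausdorff.

\section{The Pleated Surfaces}\label{sec:pleated}

\begin{defin}
A map $f:\HH\to\B$, not necessarily continuous, is {\em $(R,\eta)$-straight at $z$} if there is a disc $F$ such that $d(f(u),F(u))\le\eta$ whenever $d(u,z)\le R$.
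\end{defin}

\begin{prop}\label{prop:straight}
Given $R,\eta,m>0$, there is $\delta_1>0$, independent of $g$ and $n$, with the following property. Suppose that $\delta<\delta_1$ and that $\rho(c)$ is loxodromic for some curve $c$. Then there are a hyperbolic metric on $X$ and a $\rho$-equivariant map $f:\HH=\widetilde X\to\B$ which is $(R,\eta)$-straight at every point of injectivity radius at least $m/2$.
\end{prop}

We first construct the metric. The proposition will then follow from Lemmas \ref{lem:one} and \ref{lem:many}.

\subsection{The hyperbolic metric}
Orient $c$ and choose an ideal triangulation $\Delta$ of $X\setminus c$. Each lift of $c$ is translated forward by a conjugate $\gamma$ of $c$. Let $\xi$ send both sides of this lift to the attracting fixed point of $\rho(\gamma)$. By Lemma \ref{lem:sum} and (\ref{eq:delta}), every triangle has an image of positive area, so its three image vertices are distinct.

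There is a unique triple of pairwise tangent horospheres centered at three distinct boundary points. The points of tangency mark a point on each of the three connecting geodesics. Make each lifted triangle $T$ an oriented ideal hyperbolic triangle, and map its sides isometrically onto those of $\xi(T)$, marked point to marked point. Explicitly, identify $T$ with the triangle $(0,1,\infty)$ of $\HH$, and put $\xi(T)$ in the position (\ref{eq:normal}). The sides ending at $\infty$ are then mapped by
\begin{equation}\label{eq:sides}
iy\mapsto(0,iy),\qquad 1+iy\mapsto(v,e^{i\theta_T}+iy).
\end{equation}
Glue adjacent triangles by the isometry of their common side for which the two maps agree. This gives a hyperbolic metric on $X\setminus c$ and an equivariant map $f_0$ on the lifted edges.

Fix a lift $\tilde c$ of $c$, with $\gamma$ as above. Choose coordinates in which $\rho(\gamma)$ has attracting fixed point $\infty$ and repelling fixed point $(0,0)$. It then multiplies heights by $e^{\ell_\rho(c)}$. The triangles having a given side of $\tilde c$ as a vertex form a {\em fan}. Develop the fan in $\HH$ with this vertex at $\infty$. By (\ref{eq:sides}), after a dilation of $\HH$, the map $f_0$ preserves height on all the vertical edges. So the edge $(t,\infty)$ is mapped by
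\begin{equation}\label{eq:fan}
t+iy\mapsto(v_t,\zeta_t+iy),\qquad (v_t,\zeta_t)\in\partial\B .
\end{equation}
By equivariance, $\gamma$ acts on the fan as a dilation by $e^{\ell_\rho(c)}$, which we may take to be centered at $0$. The fan thus fills a quadrant, and its completion adds the geodesic $(0,\infty)$. The fans on the two sides of $\tilde c$ fill opposite quadrants. Glue them along $(0,\infty)$, preserving height, and put $f_0(iy)=(0,iy)$.

We obtain a hyperbolic metric on $X$, and a geodesic lamination consisting of $c$ and the edges of $\Delta$, which spiral onto $c$. For each lifted leaf $e$, let $F_e$ be the disc extending $f_0|_e$. Then $F_{\beta e}\circ\beta=\rho(\beta)\circ F_e$ for all $\beta\in\pi_1(X)$. In (\ref{eq:fan}), the point $(v_t,\zeta_t)$ tends to the repelling fixed point as $t\to0$. Hence
\begin{equation}\label{eq:limit}
F_e\to F_{\tilde c}\ \text{ pointwise, as $e$ runs through a fan towards $\tilde c$.}
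\end{equation}

\subsection{The bending estimate}
Let $e,e'$ be two sides of a lifted triangle $T$, and let $u\in\HH$. Consider the horocycle through $u$ centered at their common vertex, and denote by $w(u)$ the length of its arc between $e$ and $e'$.

\begin{lemma}\label{lem:one}
We have $d(F_e(u),F_{e'}(u))\le2\sqrt{\theta_T\,w(u)}$.
\end{lemma}
\begin{proof}
Use the coordinates of (\ref{eq:sides}), and write $\theta=\theta_T$ and $y=\operatorname{Im}u$. Then $w(u)=1/y$, $F_e(u)=(0,u)$ and $F_{e'}(u)=(v,u-1+e^{i\theta})$. By (\ref{eq:distance}), the distance $d$ between these points satisfies
$$
1+\frac{d^2}{8}\le\cosh\frac d2=\frac{|2iy+1-e^{-i\theta}|}{2y}\le1+\frac{\theta}{2y}.
$$
\end{proof}

\begin{lemma}\label{lem:many}
Let $D\subset\HH$ be a closed ball of radius $R$, whose center has injectivity radius at least $m/2$. If two leaves $e,e'$ meet $D$, then
$$
d(F_e(u),F_{e'}(u))\le C\sqrt\delta\qquad\text{for all }u\in D,
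$$
where $C$ depends only on $R$ and $m$.
\end{lemma}
\begin{proof}
Join $e$ to $e'$ by a geodesic segment in $D$. It meets finitely many lifts of $c$. The triangles $T_i$ that it crosses accumulate only on these lifts, and do so through fans. Let $p_i$ be the point where the segment enters $T_i$. Put $w_i=w(p_i)$, computed for the sides of entry and exit. The function $\log w$ is $1$-Lipschitz, so Lemma \ref{lem:one} and (\ref{eq:limit}) give
\begin{equation}\label{eq:chain}
d(F_e(u),F_{e'}(u))\le2e^{R}\sum_i\sqrt{\theta_{T_i}w_i}.
\end{equation}
The distance from $p_i$ to the side of exit is $\operatorname{arcsinh}w_i$. These distances add up to at most $2R$, so $\sum_iw_i\le\sinh2R$.

Fix a triangle $T$ of $\Delta$, and consider the indices $i$ for which $T_i$ is a lift of $T$. Let $W_T$ be the largest of the corresponding $w_i$, or $0$ if there is none. For any $t>0$, the points $p_i$ with $t/2<w_i\le t$ lie on lifts of six arcs of length $\log2$ in the sides of $T$. The orbit of the center of $D$ is $m$-separated. Hence the number of lifts of such an arc that meet $D$ is bounded in terms of $R$ and $m$. Summing over $t=2^{-k}W_T$, $k\ge0$, we get
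$$
\sum_{T_i\text{ a lift of }T}\sqrt{w_i}\le C'\sqrt{W_T},\qquad C'=C'(R,m).
$$
By the Cauchy--Schwarz inequality and Lemma \ref{lem:sum}, the sum in (\ref{eq:chain}) is at most
$$
C'\sum_T\sqrt{\theta_TW_T}\le C'\sqrt{\pi\delta\sinh2R}.
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:straight}]
Every $u\in\HH$ is within distance $1$ of a leaf $e(u)$, which we choose equivariantly. Put $f(u)=F_{e(u)}(u)$. Let $z$ have injectivity radius at least $m/2$, and apply Lemma \ref{lem:many} to the ball of radius $R+1$ about $z$. It shows that $f$ is within $C\sqrt\delta$ of $F_{e(z)}$ on the ball of radius $R$.
\end{proof}

\section{The Lengths of Simple Closed Curves}\label{sec:length}

For a hyperbolic isometry $a$ of $\HH$ with translation length $\ell$, put
$$
s_a(z)=2\sinh\frac{d(z,az)}2=2\sinh\frac\ell2\,\cosh d(z,\operatorname{axis}(a)).
$$
The function $\log s_a$ is $1$-Lipschitz. We call $U_a(r)=\{s_a<r\}$ a {\em tube}.

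Suppose that $0<2m<r<1$ and that $X$ has a hyperbolic metric. Let $\Gamma$ be the set of primitive closed geodesics of length less than $m$. By the collar theorem \cite[Chapter 4]{Bu}, $\Gamma$ is a multicurve. The tubes $U_a(2)$ about its lifts lie over the standard collars, and are pairwise disjoint. Let $X_0\subset X$ be the complement of the image of the smaller tubes $U_a(r)$. These are at least $2\log(2/r)$ apart, and the injectivity radius on $X_0$ is at least $m/2$. Put
$$
L=8h+14,\qquad r_0=2e^{-L/2}.
$$

\begin{prop}\label{prop:length}
Given $0<r\le r_0$, there are $m\in(0,r/2)$ and $\delta_2\in(0,1/2)$, independent of $g$ and $n$, with the following property. Suppose that $\delta<\delta_2$ and that some curve has loxodromic holonomy. Then $X$ has a hyperbolic metric such that:
\begin{enumerate}
\item $\ell_\rho(b)\ge\frac12\length(b\cap X_0)$ for every simple closed geodesic $b$.
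\item $\ell_\rho(a)<2r$ for every $a\in\Gamma$.
\item If $\Gamma$ is empty, then $\rho$ is discrete, faithful and convex cocompact.
\end{enumerate}
\end{prop}

The proposition follows from Lemmas \ref{lem:cross} and \ref{lem:global}. The first treats the passage through a tube, and assumes no straightness deep inside it.

\begin{lemma}\label{lem:cross}
Given $0<r<1$, the following holds if $m$ and $\eta$ are small enough and $R$ is large enough, independently of $n$. Let $a$ be a hyperbolic isometry of $\HH$ with translation length less than $m$. Let $A\in\PU(n,1)$ and $f:\HH\to\B$ satisfy $f\circ a=A\circ f$. Suppose that $p,p'$ lie on different boundary components of $U_a(r)$, and that $f$ is $(R,\eta)$-straight at both. Then:
\begin{enumerate}
\item $d(f(p),f(p'))\ge L$.
\item $(f(z)|f(p'))_{f(p)}\le h+3$ whenever $p\in[z,p']$ and $d(z,p)\le2L$.
\end{enumerate}
\end{lemma}
\begin{proof}
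Assume that $\eta\le1/4$ and $R\ge2L$. Let $F,F'$ be the discs given at $p,p'$, and put $\Pi=\Pi_F$. Since $d(p,ap)\le r<1$, we have
\begin{equation}\label{eq:almost}
d(F(au),AF(u))\le2\eta\qquad\text{if }d(u,p)\le R-1,
\end{equation}
and likewise for $F'$ and $p'$. We claim that
\begin{equation}\label{eq:proj}
d(\Pi(Ax),a\Pi(x))\le\sqrt{8\eta(M+1)}\qquad\text{if }d(x,F(p))\le M\le R-2 .
\end{equation}
Indeed, $G=A^{-1}Fa$ is a disc with $\Pi_G=a^{-1}\Pi A$. The points $u=\Pi(x)$ and $u'=\Pi_G(x)$ are within $M+2\eta$ of $p$. By (\ref{eq:almost}),
$$
d(x,F(u'))\le d(x,G(u'))+2\eta\le d(x,G(u))+2\eta\le d(x,F(u))+4\eta .
$$
As $\B$ has non-positive curvature, it follows that
$$
d(u,u')^2\le d(x,F(u'))^2-d(x,F(u))^2\le8\eta(M+1),
$$
which is (\ref{eq:proj}).

\medskip\noindent
{\em Part 1}. Suppose that (1) fails along a sequence of examples with $m\to0$, $\eta\to0$ and $R\to\infty$. The dimension $n$ may vary along the sequence. Consider the holomorphic maps
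$$
\varphi=\Pi\circ F':\HH\longrightarrow\HH .
$$
They satisfy $d(\varphi(p'),p)\le L+2\eta$. By (\ref{eq:almost}) and (\ref{eq:proj}), $d(\varphi(au),a\varphi(u))\to0$ uniformly for $u$ at bounded distance from $p'$.

Choose holomorphic upper half-plane coordinates on the source in which $p'=i/r$, and in which the shortest segment from $p'$ to the axis of $a$ points upward. Choose coordinates on the target in the same way, using $p$. In either system, $a$ converges along a subsequence to one of the translations $\zeta\mapsto\zeta\pm1$. The two signs are opposite, because $p$ and $p'$ lie on opposite sides of the axis. By Montel's theorem, a subsequence of the maps converges to a holomorphic map $\varphi:\HH\to\HH$ with
$$
\varphi(\zeta+1)=\varphi(\zeta)-1 .
$$
The function $\varphi(\zeta)+\zeta$ is holomorphic with period $1$. Its mean $\kappa$ over a horizontal segment of length $1$ is therefore independent of the height $y$. So the mean of $\operatorname{Im}\varphi$ at height $y$ is $\operatorname{Im}\kappa-y$. This is negative for large $y$, a contradiction.

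\medskip\noindent
{\em Part 2}. Put $t=h+2$, and suppose that (2) fails. Then $(F(z)|f(p'))_{F(p)}\ge t$. Let $z_t\in[p,z]$ and $x\in[F(p),f(p')]$ be at distance $t$ from $p$ and $F(p)$, respectively. By (H2), $d(x,F(z_t))\le h$. Hence $u=\Pi(x)$ satisfies $d(u,z_t)\le h$.

The isometry $A$ moves each of $F(p)$ and $f(p')$ by at most $r+2\eta$. Its displacement function is convex, so the same bound holds at $x$. If $\eta$ is small, then (\ref{eq:proj}) with $M=t$ gives $d(u,au)\le2r$. Thus
$$
s_a(u)\le2\sinh r<3r .
$$

On the other hand, the geodesic through $p'$, $p$ and $z$ crosses the axis between $p'$ and $p$. Along it, the hyperbolic sine of the distance to the axis is proportional to that of the distance to the crossing point. So it grows by a factor of at least $e^t$ from $p$ to $z_t$. If $m$ is small, then $\tanh d(p,\operatorname{axis}(a))\ge1/2$, and therefore $s_a(z_t)\ge e^tr/2$. This gives
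$$
s_a(u)\ge e^{t-h}r/2=e^2r/2>3r,
$$
a contradiction.
\end{proof}

The next lemma is a standard local-to-global principle.

\begin{lemma}\label{lem:global}
Let $x_0,\dots,x_k\in\B$ satisfy $d(x_i,x_{i+1})>4h+6$ and $(x_{i-1}|x_{i+1})_{x_i}\le h+3$ for all $i$. Then
$$
d(x_0,x_k)\ge\sum_{i=0}^{k-1}\big(d(x_i,x_{i+1})-4h-6\big).
$$
\end{lemma}
\begin{proof}
It suffices to show that $(x_0|x_{i+1})_{x_i}\le2h+3$ for all $i$. This holds for $i=0$. If it holds for $i-1$, then
$$
(x_0|x_{i-1})_{x_i}=d(x_{i-1},x_i)-(x_0|x_i)_{x_{i-1}}>2h+3 .
$$
By (H1), the smaller of $(x_0|x_{i-1})_{x_i}$ and $(x_0|x_{i+1})_{x_i}$ is at most $2h+3$. So the bound holds for $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:length}]
Choose $m<r/2$, $\eta<r/4$ and $R\ge2L$ as in Lemma \ref{lem:cross}. Take $\delta_2<\min\{\delta_1,1/2\}$, and take the metric and the map $f$ from Proposition \ref{prop:straight}. Then $f$ is $(R,\eta)$-straight at every point over $X_0$.

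Assertion (1) is trivial for $b\in\Gamma$. Let $b\notin\Gamma$ be a simple closed geodesic, and let $\tilde b$ be a lift, with deck transformation $\beta$. If $\tilde b$ meets a tube $U_a(r)$, then it crosses the axis of $a$. Otherwise its distance $d_0$ from the axis would satisfy $\sinh d_0\,\sinh(\ell/2)<1$, where $\ell$ is the translation length of $a$. The orthogonal projection of $\tilde b$ to the axis would then be longer than $\ell$. So $\tilde b$ would cross $a\tilde b$, although $b$ is simple.

Choose $z_0\in\tilde b$, on the boundary of a tube if $\tilde b$ meets one, and let $N$ be large. The segment $[z_0,\beta^Nz_0]$ consists of crossings of tubes, alternating with segments over $X_0$ of length at least $L$. Cut the latter into pieces of length between $L$ and $2L$. Let $z_0,\dots,z_k$ be all the division points, and put $x_i=f(z_i)$.

For a piece over $X_0$, straightness gives $d(x_i,x_{i+1})\ge d(z_i,z_{i+1})-2\eta$. For a crossing, Lemma \ref{lem:cross} gives $d(x_i,x_{i+1})\ge L$. The product $(x_{i-1}|x_{i+1})_{x_i}$ is at most $3\eta$ if both adjacent pieces lie over $X_0$. Otherwise exactly one of them is a crossing, and the product is at most $h+3$ by Lemma \ref{lem:cross}. Since $4h+6+2\eta<L/2$, Lemma \ref{lem:global} yields
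$$
d(x_0,\rho(\beta)^Nx_0)\ge\frac N2\,\length(b\cap X_0).
$$
Dividing by $N$ and letting $N\to\infty$ proves (1).

If $p\in\partial U_a(r)$, then $\rho(a)$ moves $f(p)$ by at most $r+2\eta$. This proves (2). If $\Gamma$ is empty, the argument for (1) applies to every geodesic segment in $\HH$ of length at least $L$. The orbit map of $\rho$ is then a quasi-isometric embedding, which proves (3).
\end{proof}

A simple closed geodesic outside $\Gamma$ has length at least $m$ in $X_0$. We therefore have the following collar lemma.

\begin{cor}\label{cor:collar}
Under the hypotheses of Proposition \ref{prop:length}, every curve $b$ with $\ell_\rho(b)<m/2$ belongs to $\Gamma$. In particular, no two such curves cross.
\end{cor}

\section{The Existence of Loxodromic Curves}\label{sec:example}

From now on, $m$ and $\varepsilon:=\delta_2$ denote the constants of Proposition \ref{prop:length} for $r=r_0$, and we assume that
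\begin{equation}\label{eq:large}
\delta<\varepsilon .
\end{equation}

\begin{prop}\label{prop:lox}
For every $[\rho]\in\N_\tau$, some curve has loxodromic holonomy.
\end{prop}

By connectedness, it will be enough to find one such point of $\N_\tau$. The following example is also used for Theorem \ref{thm:both}.

\begin{lemma}\label{lem:example}
Suppose $\delta>0$. Let $W\subset X$ be a one-holed torus, let $c\subset W$ be a non-separating curve, and let $\lambda>0$. There is $[\rho]\in\N_\tau$ such that $\rho(c)$ has an isolated fixed point in $\B$, every curve in $X\setminus W$ has loxodromic holonomy, and $\ell_\rho(\partial W)=\lambda$.
\end{lemma}
\begin{proof}
Put $\alpha=\pi\delta$. Then $n\ge2$, $0<\alpha<\pi$ and $(n+1)\alpha\in2\pi\Z$. Take a hyperbolic quadrilateral with a base of length $\lambda/2$, right angles at the base, and two angles $\alpha/2$. Double it along its other three sides. The result has a geodesic boundary of length $\lambda$ and two cone points of angle $\alpha$. Glue it to a hyperbolic structure on $X\setminus W$ with boundary length $\lambda$. We get a closed cone surface of genus $g-1$ and area $2\pi(2g-2)-2\alpha=2\pi\tau$. Identify the complement of the cone points with $X\setminus c$, and let $c_1,c_2$ be the positively oriented loops around them.

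Lifts of the holonomy to $\SU(1,1)$ correspond to spin structures on $X\setminus c$. Let $j$ be the lift given by a spin structure that extends over both cone points. These points have isomorphic neighborhoods, so $j(c_1)$ and $j(c_2)$ have the same eigenvalue $\nu=\pm e^{-i\alpha/2}$ on their negative eigenlines. Put
$$
Q=\nu\cdot\operatorname{diag}(e^{-i\alpha},-1,\dots,-1)\in\UU(n-1).
$$
Then $\det Q^2=e^{-i(n+1)\alpha}=1$, so $Q^2$ is a commutator in $\UU(n-1)$. Since $X\setminus c$ has positive genus, there is a representation $u:\pi_1(X\setminus c)\to\UU(n-1)$ with $u(c_1)=u(c_2)=Q$.

Let $\rho=u\oplus j$. Each $\rho(c_i)$ fixes a point of $\B$, where its derivative has eigenvalues
$$
e^{i\alpha},\ e^{-i\alpha},\ -1,\ \dots,\ -1 .
$$
This list does not contain $1$, so the fixed point is isolated. The list is invariant under inversion, so $\rho(c_2)$ is conjugate to $\rho(c_1)^{-1}$ in $\PU(n,1)$. Hence $\rho$ extends to $\pi_1(X)$. Compute its Toledo invariant as in Lemma \ref{lem:sum}, with vertices at the fixed points. The total area of the triangles is the area of the cone surface, so the invariant is $\tau$.
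\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lox}]
For $\delta=0$ this follows from Toledo's theorem \cite{To}. Suppose $\delta>0$, and let $\mathcal L\subset\N_\tau$ be the locus where some curve is loxodromic. It is open, and it is non-empty by Lemma \ref{lem:example}. Fix two curves $a,b$ that cross. By Corollary \ref{cor:collar},
$$
\mathcal L=\{[\rho]\in\N_\tau:\max(\ell_\rho(a),\ell_\rho(b))\ge m/2\}.
$$
So $\mathcal L$ is closed, and Theorem \ref{thm:connected} gives $\mathcal L=\N_\tau$.
\end{proof}

Thus Proposition \ref{prop:length} and Corollary \ref{cor:collar} apply at every point of $\N_\tau$. Theorem \ref{thm:stable} follows from Proposition \ref{prop:lox} and from parts (2) and (3) of Proposition \ref{prop:length}, with $r=\min\{r_0,\mu/2\}$.

\section{The Orbits of the Mapping Class Group}\label{sec:dynamics}

We keep the assumption (\ref{eq:large}). The action is written $\phi[\rho]=[\rho\circ\phi^{-1}]$, and $i(a,b)$ denotes geometric intersection number. By Corollary \ref{cor:collar}, each $C(\rho)$ is a multicurve, which is part (1) of Theorem \ref{thm:main}. The other parts follow from the next proposition.

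\begin{prop}\label{prop:return}
Suppose that $[\rho_k]\to[\rho]$ and that $\phi_k[\rho_k]$ converges in $\N_\tau$, where $\phi_k\in\Mod(X)$. Then, along a subsequence,
$$
\phi_k=\psi\,t_k,\qquad\psi\in\Mod(X),\quad t_k\in\Tw(C(\rho)).
$$
If $[\rho_k]=[\rho]$ for all $k$, one may take $t_k\in\Tw(E(\rho))$.
\end{prop}

We first restate Proposition \ref{prop:length} without reference to the metric.

\begin{lemma}\label{lem:marking}
There is a constant $C_g$, depending only on $g$, with the following property. For each $[\rho]\in\N_\tau$ there are a multicurve $\Gamma\supset C(\rho)$ and a finite set of curves $\mathcal S\supset\Gamma$ such that:
\begin{enumerate}
\item $\Tw(\Gamma)$ has finite index in the group of mapping classes fixing every curve of $\mathcal S$.
\item $i(a,b)\le C_g\,\ell_\rho(b)$ for every $a\in\mathcal S$ and every curve $b$.
\end{enumerate}
\end{lemma}
\begin{proof}
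Take the metric and the multicurve $\Gamma$ of Proposition \ref{prop:length}. By Bers' theorem \cite[Chapter 5]{Bu}, $\Gamma$ extends to a pants decomposition $P$ whose lengths are bounded in terms of $g$. For each $a\in P\setminus\Gamma$, choose a shortest curve that crosses $a$ and no other curve of $P$. Since $a$ has length at least $m$, this transversal also has length bounded in terms of $g$. Let $\mathcal S$ consist of $P$ and the transversals.

The group $\Tw(P)$ has finite index in the stabilizer of $P$ \cite[Section 3.6]{FM}. An element of $\Tw(P)$ fixes the transversal to $a$ exactly when its exponent along $a$ is zero. This proves (1).

If $a\in\mathcal S\setminus\Gamma$, then its standard collar is disjoint from those of $\Gamma$. So this collar lies in $X_0$, and its width is bounded below in terms of $g$. The geodesic $b$ traverses it once for each intersection with $a$. If $a\in\Gamma$, then each intersection gives arcs of $b$ traversing $U_a(2)\setminus U_a(r_0)$, of total length at least $L$. In both cases $i(a,b)$ is at most a constant times $\length(b\cap X_0)$, and (2) follows.
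\end{proof}

Fix a finite set $\mathcal F$ of curves that fills $X$. For each $N$, only finitely many curves $a$ satisfy $i(a,b)\le N$ for all $b\in\mathcal F$.

\begin{proof}[Proof of Proposition \ref{prop:return}]
Let $\Gamma_k\subset\mathcal S_k$ be given by Lemma \ref{lem:marking} for $\rho_k$. For $a\in\mathcal S_k$ and $b\in\mathcal F$, we have
$$
i(a,b)\le C_g\,\ell_{\rho_k}(b),\qquad i(\phi_ka,b)=i(a,\phi_k^{-1}b)\le C_g\,\ell_{\phi_k\rho_k}(b).
$$
The right-hand sides are bounded. After passing to a subsequence, $\mathcal S_k=\mathcal S$, $\Gamma_k=\Gamma$, and $\phi_ka$ is independent of $k$ for each $a\in\mathcal S$. By Lemma \ref{lem:marking} (1), along a further subsequence $\phi_k=\psi t_k$ with $t_k\in\Tw(\Gamma)$. Then $t_k[\rho_k]$ converges.

Fix $a\in\Gamma$, and let $N_k$ be the exponent of $t_k$ along $a$. Choose a lift of $a$, with deck transformation $\gamma$. Let $\Lambda_1,\Lambda_2$ be the stabilizers of the two adjacent components of the preimage of $X\setminus\Gamma$. Choose representatives with $\rho_k\to\rho$. The class $t_k[\rho_k]$ has a representative $\rho_k'$ which equals $\rho_k$ on $\Lambda_1$, and equals the conjugate of $\rho_k$ by $\rho_k(\gamma)^{\pm N_k}$ on $\Lambda_2$. Choose $g_k$ so that $g_k\rho_k'g_k^{-1}$ converges. Apply Lemmas \ref{lem:nofix} and \ref{lem:proper} to $\Lambda_1$ and to $\Lambda_2$. They show that $g_k$ and $g_k\rho_k(\gamma)^{\pm N_k}$ are bounded. Hence $\rho_k(\gamma)^{N_k}$ is bounded.

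If $a\notin C(\rho)$, then $\ell_{\rho_k}(a)\to\ell_\rho(a)>0$, so $N_k$ is bounded. If $\rho_k=\rho$ and $a\notin E(\rho)$, then the powers of $\rho(\gamma)$ leave every compact set, so again $N_k$ is bounded. Pass to a subsequence on which these bounded exponents are constant, and absorb the corresponding twists into $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(2) Write $E=E(\rho)$, and represent each $a\in E$ by an element of $\pi_1(X)$. The group
$$
K=\prod_{a\in E}\overline{\langle\rho(a)\rangle}
$$
is a compact abelian Lie group. Cut the flat bundle along $E$, and reglue it by elements of these factors, which centralize the holonomy of the cuts. This defines a continuous map $\beta:K\to\N_\tau$. It carries translation by $\rho(a)^{\pm1}$ to the Dehn twist along $a$, and these translations generate a dense subgroup of $K$. So $\beta(K)=O(\rho)$, and the closed relation $\beta(k)=\beta(k')$ is invariant under all translations of $K$. Thus $\beta$ identifies $O(\rho)$ with the quotient of $K$ by a closed subgroup. Every $\Tw(E)$-orbit in $O(\rho)$ is dense, and Haar measure is the only invariant probability measure.

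Let $[\rho']\in O(\rho)$. Regluing preserves the conjugacy class of the holonomy of every curve that does not cross $E$. The curves that do cross $E$ are loxodromic for $\rho'$, by (1). Hence $E(\rho')=E$ and $O(\rho')=O(\rho)$. The sets $O(\rho)$ therefore form a partition of $\N_\tau$, and $\Mod(X)$ permutes them.

Suppose that infinitely many distinct translates $\phi_kO(\rho)$ meet a compact set. After multiplying $\phi_k$ on the right by an element of $\Tw(E)$, we may assume that $\phi_k[\rho]$ lies in a compact neighborhood of this set. Proposition \ref{prop:return} gives $\phi_kO(\rho)=\psi O(\rho)$ along a subsequence, a contradiction. So the family of translates is locally finite. Its union is closed, and the orbit of $[\rho]$ is dense in it.

(3) The sum of the Haar probability measures of the distinct translates of $O(\rho)$ is an invariant Radon measure. Any invariant Radon measure on the orbit closure restricts to a multiple of Haar measure on $O(\rho)$, so it is a multiple of this sum. Uniqueness implies ergodicity. Conversely, $\N_\tau$ is second countable, so for an ergodic measure almost every orbit is dense in the support. The support is therefore an orbit closure.

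(4) Apply Proposition \ref{prop:return} to sequences in the stabilizer of $[\rho]$. It shows that the stabilizer meets only finitely many cosets of $\Tw(E)$.

(5) For each curve $a$, the set $Z_a=\{[\rho']\in\N_\tau:\ell_{\rho'}(a)=0\}$ is closed. By Lemma \ref{lem:marking} (2), with $b\in\mathcal F$, a compact set meets only finitely many of the $Z_a$. Hence the complement $\Omega_\tau$ of their union is open. The action on it is properly discontinuous by Proposition \ref{prop:return}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:both}]
Take $\rho$, $W$ and $c$ from Lemma \ref{lem:example}, with $\lambda<m/2$. By the implicit function theorem, every isometry near $\rho(c)$ has a fixed point in $\B$. So $c\in E(\rho')$ for all $[\rho']$ near $[\rho]$. The Dehn twist along $c$ has relatively compact orbits there, and the action is not proper.

Each $O(\rho')$ is a smooth image of a manifold of dimension at most $(3g-3)n$. The locus of irreducible representations, which carries the symplectic measure, has dimension $(2g-2)n(n+2)$. So orbit closures are null sets. As in the proof of Theorem \ref{thm:main} (3), an ergodic measure is supported on an orbit closure. Hence no invariant set of positive symplectic measure is ergodic.

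It remains to find a point of $\Omega_\tau$. Let $Y$ be the set of representations with Toledo invariant $\tau$ that agree with $\rho$ on $\pi_1(X\setminus W)$. It is a union of components of a real algebraic set, so it has finitely many components. The Dehn twist along a curve in $W$ crossing $c$ acts on $Y$, and some non-trivial power $t$ of it preserves the component $Y_0$ of $\rho$. Thus the image of $Y_0$ in $\N_\tau$ meets both $Z_c$ and $Z_{t(c)}$, where $t(c)\ne c$.

At every point of $Y$, the curves in $X\setminus W$ are loxodromic. So are the curves crossing $\partial W$, by Corollary \ref{cor:collar}. Any two of the remaining curves cross each other, since they are distinct non-peripheral curves in a one-holed torus. Hence the sets $Z_a$ are pairwise disjoint on the image of $Y$. They are closed and form a locally finite family, so they cannot cover the connected image of $Y_0$. A point that is not covered lies in $\Omega_\tau$.
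\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pA}]
Suppose that a subgroup does not act properly discontinuously. Then it contains distinct elements $\phi_k$ as in Proposition \ref{prop:return}. For distinct indices $j,k$ in the resulting subsequence, $\phi_j^{-1}\phi_k=t_j^{-1}t_k$ is a non-trivial multitwist. This proves the first assertion.

The monodromy of a hyperbolic mapping torus is pseudo-Anosov, so none of its non-trivial powers is a multitwist. It fixes the class of the restriction to $X$ of any representation of $\pi_1(M)$. By the first assertion, this restriction cannot have $|\tau|>2g-2-\varepsilon$.
\end{proof}

\end{document}
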